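\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\F{\mathbb{F}}
\newcommand\Pb{\mathbb{P}}
\newcommand\Eb{\mathbb{E}}
\newcommand\one{\mathbf{1}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\title[Martin boundary of rank one manifolds]{The Martin boundary of rank one manifolds of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The universal cover of a closed manifold of nonpositive curvature has a visual compactification and a Martin compactification. They coincide in negative curvature, and in rank one they were known to agree at generic points. We prove that they coincide whenever the flats are isolated, and that they differ whenever the fundamental group contains $\F_2\times\Z$. In dimension three, they therefore coincide exactly when all the geometric pieces are hyperbolic. We also construct a graph manifold for which neither compactification dominates the other.
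\end{abstract}
\maketitle

\section{Introduction and statement of results}

\subsection{Brownian motion on rank one manifolds}
Let $M$ be a closed connected Riemannian manifold of nonpositive sectional curvature which is not flat. Let $X$ be its universal cover and $\Gamma$ its fundamental group. The heat kernel $p_t$ of $X$ defines a Green's function
$$G(x,y)=\int_0^\infty p_t(x,y)\,dt.$$
Fix $o\in X$ and put $K_y(x)=G(x,y)/G(o,y)$. The limits of these Martin kernels as $y$ tends to infinity are positive harmonic functions. They form the Martin boundary, and adding them to $X$ gives the Martin compactification. Adding instead the endpoints of geodesic rays gives the visual compactification $\overline X=X\cup\partial X$. One compactification \emph{dominates} another if the identity of $X$ extends to a continuous map from the first to the second. They \emph{coincide} if each dominates the other.

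In negative curvature, Anderson and Schoen \cite{AS} proved that the two compactifications coincide and that every point of the Martin boundary is a minimal harmonic function. Ancona \cite{An87,An90} extended this to the case where $X$ is Gromov hyperbolic. For symmetric spaces of noncompact type and higher rank, the Martin compactification strictly dominates the visual one \cite{GJT}.

By rank rigidity \cite{Ba95}, the remaining irreducible manifolds have \emph{rank one}: some geodesic has no nonzero parallel Jacobi field orthogonal to it. For these, Ballmann \cite{Ba89} solved the Dirichlet problem on $\partial X$, and Ballmann and Ledrappier \cite{BL} identified $\partial X$ with the Poisson boundary. The strongest result on the Martin boundary that we know of is due to Cao, Fan and Ledrappier \cite{CFL}. They show that $K_y$ converges to a minimal harmonic function as $y\to\xi$, for $\xi$ in a generic subset of $\partial X$ of full harmonic measure. They present this as a partial answer to a problem of Yau \cite{Yau}.

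We take up that problem in the following form. \emph{Does the theorem of Anderson and Schoen hold for closed rank one manifolds? If it does not, does the Martin compactification at least dominate the visual one?} Both answers are negative in general, and we determine exactly when the first is positive in dimension three.

Following Hruska and Kleiner \cite{HK}, say that $X$ has \emph{isolated flats} if there is a $\Gamma$-invariant family $\mathcal F$ of flats of dimension at least two with the following properties. Every such flat of $X$ lies in a uniform neighborhood of a member of $\mathcal F$. For each $r$, the $r$-neighborhoods of distinct members of $\mathcal F$ intersect in sets of uniformly bounded diameter.

\begin{theorem}\label{thmflats}
Let $M$ be a closed rank one manifold such that $X$ has isolated flats. Then the Martin and visual compactifications coincide, and every point of the Martin boundary is minimal.
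\end{theorem}

Both conclusions fail as soon as $\Gamma$ contains $\F_2\times\Z$, where $\F_2$ is the free group of rank two.

\begin{theorem}\label{thmcentralizer}
Let $M$ be a closed rank one manifold. Suppose that $z\in\Gamma\setminus\{1\}$ has a nonamenable centralizer, and let $\xi=\lim z^no\in\partial X$.
\begin{enumerate}
\item No limit point of the sequence $(K_{z^no})$ is minimal.
\item The kernel $K_y$ has no limit as $y\to\xi$.
\end{enumerate}
\end{theorem}

The orbit of $\xi$ is dense in $\partial X$, so the exceptional set in \cite{CFL} is then dense. Our last theorem answers the second question.

\begin{theorem}\label{thmrefraction}
There is a closed rank one manifold of dimension three, and a positive harmonic function $h$ on its universal cover, such that Brownian motion conditioned by $h$ almost surely has no limit in $\overline X$. For this manifold, neither compactification dominates the other.
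\end{theorem}

\begin{corollary}\label{corclass}
Let $M$ be a closed rank one manifold. Assume that $\dim M=3$, or that $\Gamma$ is virtually cocompact special. The following are equivalent.
\begin{enumerate}
\item The Martin and visual compactifications coincide.
\item Every point of the Martin boundary is minimal.
\item The group $\Gamma$ does not contain $\F_2\times\Z$.
\item The space $X$ has isolated flats.
\end{enumerate}
In dimension three, they hold if and only if every piece of the geometric decomposition of $M$ (or of its orientation cover) is hyperbolic.
\end{corollary}

For general $M$, we do not know whether (1) implies (4).

\medskip
The plan of the proof of Theorem~\ref{thmflats} is that of Dussaule, Gekhtman, Gerasimov and Potyagailo \cite{DGGP}, who treat finitely supported random walks on groups hyperbolic relative to virtually abelian subgroups (see also \cite{DG}). Their idea is that an excursion far from a flat is much longer than its projection. By the spectral gap, the chain induced on a thick neighborhood of the flat then has large exponential moments, and the theory of Ney and Spitzer \cite{NS} applies to it. The deviation inequality of Gekhtman, Gerasimov, Potyagailo and Yang \cite{GGPY} handles the other directions.

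The theorem of \cite{DGGP} does not apply to Brownian motion. The discretization of Lyons and Sullivan \cite{LS} has infinite support, and Gou\"ezel \cite{Go} showed that exponential tails do not suffice for Ancona's inequalities. We work instead with a chain on $X$ with bounded steps. We obtain the deviation inequality from the fact that a conditioned path spends an expected time $O(r)$ in any ball of radius $r$. We then reduce the induced chain to a random walk on a lattice, by a splitting in the style of \cite{LS,Nu}.

The same bound on occupation times gives the second part of Theorem~\ref{thmcentralizer}. If the kernels converged at $\xi$, a conditioned path would have to visit exponentially many points of a ball. Nonminimal points of the kind found in the first part were known for products of trees \cite{PW} and symmetric spaces \cite{GJT}.

Theorem~\ref{thmrefraction} comes from refraction. Inside a product region $Y\times\R$, a geodesic keeps a constant slope, whereas conditioned Brownian motion changes slope when it passes between flat slabs of different widths. Alternating longer and longer stretches makes the slope oscillate. This last device is familiar from the comparison of visual boundaries \cite{BR,CK}.

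\subsection{Organization of the paper}
Section~\ref{secMartin} introduces the chain and its basic estimates. Section~\ref{secflats} contains the geometry of isolated flats. In Section~\ref{secpaths} we prove the deviation inequality and study the walk induced on a flat. These are combined in Section~\ref{secconv} to prove Theorem~\ref{thmflats}. Section~\ref{secmin} proves Theorem~\ref{thmcentralizer} and Corollary~\ref{corclass}, and Section~\ref{secrefr} proves Theorem~\ref{thmrefraction}. The manifold used there is built in the appendix.

\section{Martin boundaries of Brownian motion}\label{secMartin}
From now on $M$ has rank one, so that $\Gamma$ acts minimally on $\partial X$ \cite[Chapter~III]{Ba95}. Balls are closed. We write $f\asymp f'$ when $f/f'$ lies between two positive constants.

The group $\Gamma$ is nonamenable \cite{AB}, so the bottom $\lambda_0$ of the spectrum of $-\Delta$ is positive \cite{Br}. We use the following classical facts, for which see \cite{An87,An90,Su}. The function $G$ is symmetric and decays exponentially with the distance. There is a positive function $\phi$ with $\Delta\phi=-\lambda_0\phi$. For every positive harmonic $h$, Brownian motion conditioned by $h$ converges almost surely in the Martin compactification. Recall that $h$ is \emph{minimal} if every positive harmonic function $h'\leq h$ is proportional to $h$.

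Put $g_y=\min(G(\cdot,y),a_0)$, where the constant $a_0$ is so large that $g_y=G(\cdot,y)$ outside $B(y,1)$. Let $\mathcal H$ be the set of positive superharmonic functions whose logarithm is $\Lambda$-Lipschitz. By the gradient estimate \cite{CY}, we can fix $\Lambda$ so that $\mathcal H$ contains $\phi$, all the $g_y$ and all positive harmonic functions.

\medskip
We now discretize time. Starting from $x$, draw $r$ uniformly in $[1,2]$. Run Brownian motion until time $1$ or until it reaches distance $r$ from $x$, whichever comes first. Let $T(x,\cdot)$ be the law of the final position, let $(\omega_n)$ be the Markov chain with kernel $T$, and put $U=\sum_{n\geq0}T^n$. The kernel $T$ is $\Gamma$-invariant. The heat kernel at time $1$ is bounded, so are the Poisson kernels of the balls $B(x,r)$ at their centers, and the Dirichlet heat kernel of $B(x,1)$ is positive. By cocompactness,
\begin{equation}\label{eqdensity}
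c\,\one_{d(x,y)\leq1/2}\,dy\leq T(x,dy)\leq C\,\one_{d(x,y)\leq2}\,dy.
\end{equation}
If $h\in\mathcal H$, then $Th\leq h$, with equality at $x$ when $h$ is harmonic on $B(x,2)$. By Dynkin's formula, $\phi(x)-T\phi(x)$ is $\lambda_0$ times the expected integral of $\phi$ along one step, which is at least $c\phi(x)$. Hence
$$T\phi\leq\theta\phi\quad\text{for some }\theta<1.$$

For $h\in\mathcal H$, let $\Pb^h_x$ be the law of the chain started at $x$ with sub-Markov kernel $T(x,dy)h(y)/h(x)$. If $h$ is harmonic, this chain lives forever. If $h=g_y$, it can die only in $B(y,3)$. It does die almost surely, because the maximum principle gives $g_y\leq C_y\phi$, so that $T^ng_y\to0$.

\begin{lemma}\label{lemoccupation}
Let $h\in\mathcal H$, $x,w\in X$ and $r\geq1$.
\begin{enumerate}
\item We have $\Pb^h_x(\omega_n\in B(x,r))\leq e^{2\Lambda r}\theta^n$.
\item Under $\Pb^h_x$, the expected number of visits to $B(w,r)$ is at most $Cr$, where $C$ depends only on $M$.
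\end{enumerate}
\end{lemma}

\begin{proof}
On $B(x,r)$ we have $h/h(x)\leq e^{2\Lambda r}\phi/\phi(x)$. The first claim follows from $T^n\phi\leq\theta^n\phi$. For the second, restart the chain at its first visit to $B(w,r)$. The expectation is then at most $\sum_n\min(1,e^{4\Lambda r}\theta^n)\leq Cr$.
\end{proof}

\begin{lemma}\label{lemhitting}
For $R\geq3$ and $h\in\mathcal H$, with constants depending only on $M$ and $R$,
$$\Pb^h_x\big(\text{the chain visits }B(w,R)\big)\asymp\frac{g_w(x)h(w)}{h(x)}.$$
Moreover, $U(x,B(w,1/4))\asymp g_w(x)$.
\end{lemma}

\begin{proof}
Let $H$ be the probability that the unconditioned chain visits $B(w,R)$. Since $h\asymp h(w)$ on this ball, the left side is comparable to $Hh(w)/h(x)$. For $h=g_w$ the left side equals $1$, so $H\asymp g_w(x)$. Finally, $U(\cdot,B(w,1/4))$ is bounded above by Lemma~\ref{lemoccupation}, and bounded below on $B(w,R)$ by \eqref{eqdensity}. It is therefore comparable to $H$.
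\end{proof}

\section{Manifolds with isolated flats}\label{secflats}

\subsection{Isolated flats and the Floyd metric}
For $w\in X$, let $\delta_w$ be the length metric obtained by multiplying the length element by $(1+d(w,\cdot))^{-3}$. This is a Floyd metric, and $\delta_w\leq(1+d(w,w'))^3\delta_{w'}$.

Suppose a geodesic segment lies at distance $R$ from $w$. Its point at distance $t$ from the projection of $w$ is at distance at least $\max(R,t)$ from $w$. This gives Karlsson's estimate \cite{Ka}:
\begin{equation}\label{eqKarlsson}
\delta_w(y,y')\leq3\,d(w,[y,y'])^{-2}.
\end{equation}
If $y$ and $y'$ tend to the same point of $\partial X$, then $[y,y']$ leaves every ball. So $\delta_w$ extends to a pseudometric on $\overline X$, jointly continuous in its three variables.

In the rest of this section, $X$ has isolated flats. We use three published results.
\begin{itemize}
\item The family $\mathcal F$ has finitely many orbits, the stabilizer of each $F\in\mathcal F$ acts cocompactly on $F$, and $\Gamma$ is hyperbolic relative to these stabilizers \cite{HK}. We denote its Bowditch boundary by $\partial_B\Gamma$.
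\item For some $a<1$, the identity of $\Gamma$ extends to a continuous equivariant map from the Floyd completion of a Cayley graph, with rescaling function $a^n$, onto $\Gamma\cup\partial_B\Gamma$ \cite{Ger}.
\item The space $\partial_B\Gamma$ is equivariantly homeomorphic to the quotient of $\partial X$ in which each $\partial F$, $F\in\mathcal F$, is collapsed to a point \cite{Tr}.
\end{itemize}

\begin{proposition}\label{propkernel}
If $\xi\neq\xi'$ in $\partial X$ and $\delta_o(\xi,\xi')=0$, then $\xi$ and $\xi'$ lie in the boundary of the same $F\in\mathcal F$.
\end{proposition}

\begin{proof}
The orbit map is a quasi-isometry and $a^n$ decays faster than any power of $n$. Hence the Floyd distance between $g$ and $g'$ in the Cayley graph is at most $C\delta_o(go,g'o)$. The second result above thus gives a continuous equivariant map $f_1:\partial X\to\partial_B\Gamma$ with $f_1(\xi)=f_1(\xi')$. Let $f_2$ be the quotient map of the third result. It suffices to show that $f_1=f_2$.

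Let $g$ be loxodromic on $\partial_B\Gamma$, with attracting and repelling points $g^+$ and $g^-$. The set $\{f_1\neq g^-\}$ is open and nonempty, and $f_2^{-1}(g^-)$ is a single point. Choose $\zeta$ which neither map sends to $g^-$. Both maps send any limit point of $(g^n\zeta)$ to $g^+$. The closed invariant set $\{f_1=f_2\}$ is therefore nonempty, and by minimality it equals $\partial X$.
\end{proof}

\subsection{Projections and conical points}
\begin{lemma}\label{lemproj}
Let $F\in\mathcal F$ and let $\pi$ be the closest point projection to $F$. There are $\delta,L>0$ such that the following holds.
\begin{enumerate}
\item If $x\in F$, $y\in X$ and $p=\pi(y)$ satisfy $d(x,p)\geq L$ and $d(y,p)\geq L$, then $\delta_p(x,y)\geq\delta$.
\item For every $j$ there is $\eta$ such that $d(y,F)\geq\eta$ and $d(y,y')\leq j$ imply $d(\pi(y),\pi(y'))\leq L$.
\item If $y\to\xi\in\partial F$, then $\pi(y)\to\xi$.
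\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise there are $x_n,y_n,p_n$ for which both distances tend to infinity and $\delta_{p_n}(x_n,y_n)\to0$. Translating by the stabilizer of $F$ and extracting, we may assume that $p_n\to p$, $x_n\to\xi\in\partial F$ and $y_n\to\xi'$. The point $\xi'$ is the end of a ray orthogonal to $F$, so $\xi'\notin\partial F$. Distinct members of $\mathcal F$ have disjoint boundaries, so $\delta_p(\xi,\xi')=0$ contradicts Proposition~\ref{propkernel}.

(2) Enlarge $L$ so that $3L^{-2}<\delta/2$. Let $p=\pi(y)$ and suppose that $d(p,\pi(y'))>L$. Since $\pi$ is $1$-Lipschitz, the segment $[y',\pi(y')]$ is at distance at least $L$ from $p$. The segment $[y,y']$ is at distance at least $\eta-j$ from $p$. By \eqref{eqKarlsson}, $\delta_p(y,\pi(y'))<\delta$ if $\eta$ is large. This contradicts (1).

(3) The point $p=\pi(y)$ tends to infinity, since otherwise $\xi$ would be the end of a ray orthogonal to $F$. Fix $x\in F$. By (1) and \eqref{eqKarlsson}, the segment $[x,y]$ passes within a bounded distance of $p$. Hence $p\to\xi$.
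\end{proof}

Call $\xi\in\partial X$ \emph{conical} if it lies in no $\partial F$ with $F\in\mathcal F$.

\begin{lemma}\label{lemconical}
If $\xi$ is conical, there are $\delta>0$ and a sequence $(w_n)$ in $X$ such that $\liminf_n\delta_{w_n}(x,\xi)>\delta$ for every $x\in X$.
\end{lemma}

\begin{proof}
First, a geodesic line with both ends in $\partial F$ is parallel to a line of $F$, and $\pi$ is isometric on it. By Lemma~\ref{lemproj}(2), it lies within distance $\eta_0$ of $F$, where $\eta_0$ is independent of $F\in\mathcal F$.

Let $c$ be the ray from $o$ to $\xi$. For each $x$ we have $\delta_{c(t)}(x,o)\to0$, so it suffices to show that $\delta_{c(t)}(o,\xi)$ does not tend to $0$. Suppose that it does. Then every line obtained as a limit of $\Gamma$-translates of $c(t_n+\cdot)$, with $t_n\to\infty$, has its ends at Floyd distance zero. By Proposition~\ref{propkernel}, it lies within $\eta_0$ of a member of $\mathcal F$. Thus, given $l$, for all large $t$ the segment $c([t,t+l])$ lies within $\eta_0+1$ of some $F_t\in\mathcal F$. If $l$ is large, isolation forces $F_t=F_{t+1}$. So $c$ stays near a single flat, which is a contradiction.
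\end{proof}

\section{Conditioned paths}\label{secpaths}

\subsection{Ancona's inequality for Brownian motion}
This subsection does not use isolated flats. Let $h$ be either a positive harmonic function or some $g_y$. Summing Lemma~\ref{lemoccupation}(2) over dyadic annuli gives, for $R\geq1$,
\begin{equation}\label{eqFloydlength}
\Eb^h_x\sum_{n\,:\,d(w,\omega_n)>R}(1+d(w,\omega_n))^{-3}\leq CR^{-2}.
\end{equation}
Each step satisfies $\delta_w(\omega_n,\omega_{n+1})\leq C(1+d(w,\omega_n))^{-3}$.

If $h$ is harmonic, the chain therefore tends to infinity and is Cauchy for $\delta_w$, almost surely. We let $\omega_\infty$ denote any of its limit points in $\partial X$. The choice does not affect Floyd distances. If $h=g_y$, we put $\omega_\infty=y$, which is within distance $3$ of the last position.

The next statement is the Brownian counterpart of the main inequality of \cite{GGPY}.

\begin{proposition}\label{propAncona}
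Suppose that $\delta_w(x,\omega_\infty)\geq\delta>0$ holds $\Pb^h_x$-almost surely. Then $h(x)\asymp g_w(x)h(w)$, with constants depending only on $M$ and $\delta$.
\end{proposition}

\begin{proof}
If the chain avoids $B(w,R)$, the sum in \eqref{eqFloydlength} is at least $\delta/C$. By Markov's inequality, this has probability at most $1/2$ once $R$ is large in terms of $\delta$. Now apply Lemma~\ref{lemhitting}.
\end{proof}

\begin{lemma}\label{lemendpoint}
If $y_j\to\xi\in\partial X$ and $K_{y_j}\to h$, then $\delta_o(\omega_\infty,\xi)=0$ holds $\Pb^h_x$-almost surely, for every $x$.
\end{lemma}

\begin{proof}
Let $d(x,y)>2n+3$, so that the chain conditioned by $g_y$ is alive at time $n$. By \eqref{eqFloydlength} and Lemma~\ref{lemoccupation}(1), for every $R\geq1$,
$$\Eb_x^{g_y}\delta_o(\omega_n,y)\leq CR^{-2}+C\sum_{i\geq n}e^{2\Lambda(R+d(o,x))}\theta^i.$$
The left side is the integral of $\delta_o(\cdot,y)K_y/K_y(x)$ against the compactly supported measure $T^n(x,\cdot)$. Taking $y=y_j$ and passing to the limit gives the same bound for $\Eb^h_x\delta_o(\omega_n,\xi)$. Let $n$ and then $R$ tend to infinity.
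\end{proof}

\subsection{The walk induced on a flat}\label{secinduced}
Assume again that $X$ has isolated flats, and fix $F\in\mathcal F$. Changing the base point only rescales the Martin kernels, so we may take $o\in F$. Identify $F$ with $\R^k$, $o$ with $0$, and $\partial F$ with the unit sphere. By Bieberbach's theorem, some subgroup $A$ of $\Gamma$ acts on $F$ as a lattice of translations. We identify $A$ with this lattice, and choose it so that its nonzero vectors have length greater than $1$.

Let $W$ be the $\eta$-neighborhood of $F$, and let $T_W$ be the kernel of the first return to $W$. The following is the analogue of the key estimate of \cite{DGGP}.

\begin{proposition}\label{propmoments}
For every $\tau>0$ there is $\eta\geq1$ such that
$$\sup_{x\in W}\int e^{\tau d(x,x')}\,T_W(x,dx')<\infty.$$
\end{proposition}

\begin{proof}
Let $j\geq1$ be an integer, and let $\eta$ be given by Lemma~\ref{lemproj}(2) for the distance $2j$. Suppose that the first return occurs at time $n$. Cutting $\omega_1,\dots,\omega_{n-1}$ into groups of $j$ steps, we get
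$$d(\omega_0,\omega_n)\leq r_n:=Ln/j+L+2\eta+4.$$
By Lemma~\ref{lemoccupation}(1) with $h=1$, the integral is at most $\sum_n\theta^ne^{(\tau+2\Lambda)r_n}$. This series converges if $j$ is large.
\end{proof}

Let $E=B(o,1/4)$ and let $\mu$ be the normalized volume on $E$. The sets $vE$, $v\in A$, are disjoint. By \eqref{eqdensity}, there is $c_0>0$ such that
$$Q(x,\cdot)=T(x,\cdot)-c_0\sum_{v\in A}\one_{vE}(x)\,v\mu$$
satisfies $Q\geq T/2$. A step made with the term $v\mu$ is a regeneration at $v$. The law of the first regeneration is
$$q_x(v)=c_0\sum_{n\geq0}Q^n(x,vE),\qquad\text{and we put}\qquad q(v)=\int q_x(v)\,\mu(dx).$$
Let $G_q(v',v)=\sum_{n\geq0}q^{*n}(v-v')$. Expanding the powers of $T$ gives
\begin{equation}\label{eqregen}
c_0U(x,vE)=\sum_{v'\in A}q_x(v')G_q(v',v).
\end{equation}

By \eqref{eqdensity}, $q$ is positive everywhere, and $q_x(0)$ is bounded below for $x$ in a compact set. For such $x$ we also have $Q(x,\cdot)\leq C\mu Q^n$ for some $n$. Since $q_x(v)=c_0\one_{vE}(x)+\int Q(x,dy)q_y(v)$, it follows that
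\begin{equation}\label{eqqx}
q_x(v)\leq C_x\,q(v)\quad\text{for all }v\in A,
\end{equation}
with $C_x$ locally bounded.

For $u\in\R^k$, put $\hat q(u)=\sum_vq(v)e^{u\cdot v}$, and let $D=\{\hat q\leq1\}$. This convex set is closed by Fatou's lemma, and bounded because $q$ is positive. Integrating \eqref{eqregen} against $\mu$ and using Lemma~\ref{lemhitting} gives $G_q(0,v)\leq Cg_{vo}(o)$ for $v\neq0$. This is summable over $A$, so $\hat q(0)<1$.

For $u\in D$, put $f_u=c_0\sum_ve^{u\cdot v}\one_{vE}$ and
$$h_u(x)=\sum_{v\in A}q_x(v)e^{u\cdot v}=\sum_{n\geq0}Q^nf_u(x).$$
This function is locally bounded above and below, and $h_u(vx)=e^{u\cdot v}h_u(x)$.

\begin{proposition}\label{propinterior}
The function $\hat q$ is finite on a neighborhood of $D$.
\end{proposition}

\begin{proof}
Fix $u\in D$ and take $W$ from Proposition~\ref{propmoments} with $\tau=|u|+1$. As $A$ acts cocompactly on $W$, we have $h_u\asymp e^{u\cdot\pi(\cdot)}$ there. Let $Q_W\leq T_W$ be the kernel of the first return to $W$ for $Q$. Since $f_u$ is supported in $W$, we have $h_u=\sum_nQ_W^nf_u$ on $W$. Consider the sub-Markov kernel
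$$\tilde Q(x,dx')=Q_W(x,dx')h_u(x')/h_u(x).$$
By the choice of $\tau$, the integrals $\int e^{d(x,x')}\tilde Q(x,dx')$ are bounded by a constant $C_1$.

A path with fewer than $n$ steps makes fewer than $n$ returns to $W$. Hence
$$1-\tilde Q^n1(x)=\frac1{h_u(x)}\sum_{i<n}Q_W^if_u(x)\geq\frac1{h_u(x)}\sum_{i<n}Q^if_u(x).$$
By \eqref{eqdensity} and cocompactness, for some $n=n_0$ the right side is at least a constant $c>0$ on all of $W$. Since $e^{\epsilon d}\leq1+\epsilon e^d$ for $0\leq\epsilon\leq1$, we obtain
$$\int e^{\epsilon d(x,x')}\tilde Q^{n_0}(x,dx')\leq1-c+\epsilon C_1^{n_0}.$$
This is less than $1$ for small $\epsilon>0$, so $\sum_n\int e^{\epsilon d(x,x')}\tilde Q^n(x,dx')$ is bounded on $W$. As $f_u\leq h_u$, the sum $\sum_vq_x(v)e^{u\cdot v+\epsilon|v|}$ is bounded for $x\in E$. Integrate it against $\mu$.
\end{proof}

We can now use the theorem of Ney and Spitzer in the following form. Their statement concerns noncentered probability measures, and this one follows by applying it to $q(v)e^{u_0\cdot v}$ for some $u_0\in\partial D$.

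\begin{theorem}[\cite{NS}]\label{thmNS}
Let $q$ be a positive function on a lattice of $\R^k$, such that $\hat q(0)<1$ and $\hat q$ is finite on a neighborhood of $D=\{\hat q\leq1\}$. Then $u\mapsto\nabla\hat q(u)/|\nabla\hat q(u)|$ is a homeomorphism from $\partial D=\{\hat q=1\}$ to the unit sphere. Denote its inverse by $\xi\mapsto u(\xi)$. If $|v_n|\to\infty$ and $v_n/|v_n|\to\xi$, then for every $v$,
$$G_q(v,v_n)/G_q(0,v_n)\to e^{u(\xi)\cdot v}.$$
\end{theorem}

\begin{corollary}\label{corflat}
Let $\xi\in\partial F$ and $u=u(\xi)$.
\begin{enumerate}
\item If $v_n\in A$ and $v_no\to\xi$, then $U(x,v_nE)/U(o,v_nE)\to h_u(x)/h_u(o)$.
\item Every positive harmonic function $h\leq Ch_u$ is proportional to $h_u$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Put $k_n(v)=G_q(v,v_n)/G_q(0,v_n)$. For $v_n\neq0$ we have $\sum_vq(v)k_n(v)=1=\hat q(u)$. By Theorem~\ref{thmNS} and Scheff\'e's lemma, $k_n$ tends to $v\mapsto e^{u\cdot v}$ in $\ell^1(q)$. By \eqref{eqregen} and \eqref{eqqx}, $c_0U(x,v_nE)/G_q(0,v_n)\to h_u(x)$.

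(2) Put $\bar h(v)=\int h\,d(v\mu)$. Then $h=Th=Qh+c_0\sum_v\bar h(v)\one_{vE}$. Iterate this identity. Since $Q^nh\leq CQ^nh_u\to0$, we get $h(x)=\sum_vq_x(v)\bar h(v)$. Integrating against the measures $v'\mu$ shows that $\bar h(v)e^{-u\cdot v}$ is a bounded harmonic function for the probability measure $q(v)e^{u\cdot v}$ on $A$. It is constant by the Choquet--Deny theorem, so $h$ is a multiple of $h_u$.
\end{proof}

\section{Convergence of Martin kernels: proof of Theorem~\ref{thmflats}}\label{secconv}

\subsection{Convergence to conical points}
\begin{proposition}\label{propconvconical}
If $\xi$ is conical, then $K_y$ converges to a minimal harmonic function $K_\xi$ as $y\to\xi$.
\end{proposition}

\begin{proof}
Let $\mathcal C$ be the set of positive harmonic functions $h$ such that $\delta_o(\omega_\infty,\xi)=0$ holds $\Pb^h_x$-almost surely for every $x$. By Lemma~\ref{lemendpoint}, it contains every limit of $K_y$ as $y\to\xi$. If $h\in\mathcal C$ and $h'\leq h$ is positive and harmonic, then $\Pb^{h'}_x$ is absolutely continuous with respect to $\Pb^h_x$, so $h'\in\mathcal C$. It therefore suffices to show that any two elements $h,h'$ of $\mathcal C$ are proportional.

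Take $(w_n)$ from Lemma~\ref{lemconical}. By Proposition~\ref{propAncona}, for each $x$ and all large $n$, both $h(x)/h(o)$ and $h'(x)/h'(o)$ are comparable to $g_{w_n}(x)/g_{w_n}(o)$. The constants do not depend on $x$, so $t=\inf h/h'$ is positive. If $h-th'$ were not zero, it would be positive and would belong to $\mathcal C$. The same argument would give $\inf(h-th')/h'>0$, contradicting the definition of $t$.
\end{proof}

\subsection{Convergence along flats}
\begin{proposition}\label{propconvflat}
Let $F\in\mathcal F$ and $\xi\in\partial F$. As $y\to\xi$, the kernel $K_y$ converges to $K_\xi=h_{u(\xi)}/h_{u(\xi)}(o)$, which is a minimal harmonic function.
\end{proposition}

\begin{proof}
We keep the notation of Section~\ref{secinduced}. Let $y\to\xi$, let $p=\pi(y)$, and choose $v\in A$ with $vo$ closest to $p$. By Lemma~\ref{lemproj}(3), $vo\to\xi$. Fix $x\in X$. We claim that, for $y$ close enough to $\xi$,
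$$g_y(x)\asymp g_p(x)g_y(p),$$
with constants independent of $x$ and $y$. If $d(y,p)\leq L$, this follows from $g_y(x)=g_x(y)$ and $g_x\in\mathcal H$. Otherwise $\delta_p(o,y)\geq\delta$ by Lemma~\ref{lemproj}(1), while $\delta_p(o,x)\to0$, and Proposition~\ref{propAncona} applies.

By the claim and Lemma~\ref{lemhitting}, $K_y(x)\asymp U(x,vE)/U(o,vE)$. By Corollary~\ref{corflat}(1), every limit of $K_y$ is at most a multiple of $h_{u(\xi)}$. By Corollary~\ref{corflat}(2), this limit equals $K_\xi$ and is minimal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmflats}]
By the two propositions, $\xi\mapsto K_\xi$ extends the identity of $X$ to a continuous map from $\overline X$ onto the Martin compactification, and all the $K_\xi$ are minimal. It remains to prove injectivity. If $K_\xi=K_{\xi'}$, then $\delta_o(\xi,\xi')=0$ by Lemma~\ref{lemendpoint}. By Proposition~\ref{propkernel}, either $\xi=\xi'$ or both points lie in some $\partial F$. In the second case, evaluating on the orbit of $A$ gives $u(\xi)=u(\xi')$, so again $\xi=\xi'$.
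\end{proof}

\section{Minimality and centralizers: proof of Theorem~\ref{thmcentralizer}}\label{secmin}
The following lemma is the averaging argument of \cite{LS}, applied to a conditioned process.

\begin{lemma}\label{lemamenable}
Let $h$ be a minimal harmonic function and let $H\leq\Gamma$. If $h\circ g$ is proportional to $h$ for every $g\in H$, then $H$ is amenable.
\end{lemma}

\begin{proof}
Fix a Borel fundamental domain for $H$ in $X$. For $f\in\ell^\infty(H)$, let $\tilde f$ equal $f(g)$ on the translate of this domain by $g$, and put
$$f_t=\frac1t\int_0^te^{s\Delta}(h\tilde f)\,ds.$$
Since $e^{s\Delta}h=h$, we have $|f_t|\leq\|f\|_\infty h$ and $|\Delta f_t|\leq2\|f\|_\infty h/t$. The weak limit of $f_t$ along a fixed ultrafilter, as $t\to\infty$, is thus harmonic and bounded in modulus by $\|f\|_\infty h$. By minimality it equals $m(f)h$ for some number $m(f)$. The functional $m$ is linear and positive, and $m(1)=1$. It is $H$-invariant because $H$ commutes with $\Delta$ and preserves the line $\R h$.
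\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmcentralizer}]
Let $H$ be a finitely generated nonamenable subgroup of the centralizer of $z$.

(1) For $g\in H$, $x\in X$ and large $n$, we have
$$G(g^{-1}x,z^no)=G(x,z^ngo)\leq e^{\Lambda d(o,go)}G(x,z^no).$$
Any limit point $h$ of $(K_{z^no})$ therefore satisfies $h\circ g^{-1}\leq C_gh$. If $h$ were minimal, Lemma~\ref{lemamenable} would show that $H$ is amenable.

(2) Suppose that $K_y\to h$ as $y\to\xi$. The centralizer of $z$ fixes $\xi$, so $\chi(g)=h(go)$ is a positive character on it. In particular $G(o,z^{n+1}o)/G(o,z^no)\to\chi(z)^{-1}$, and hence
\begin{equation}\label{eqsubexp}
G(o,z^{2n}o)=e^{o(n)}\,G(o,z^no)^2.
\end{equation}

Fix a word length $|\cdot|$ on $H$, and $\beta>0$ such that each ball of radius $l$ in $H$ has at least $e^{\beta(l-1)}$ elements. We have $d(gz^no,z^no)\leq C|g|$, whereas $d(o,z^no)$ grows linearly. So we can choose $\epsilon>0$ with the following property. For large $n$ and $|g|\leq\epsilon n$, the point $w_g=gz^no$ is far from $o$ and from $z^{2n}o$, and it is so close to $\xi$ that
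$$|\log K_{w_g}(so)-\log\chi(s)|\leq\beta/4$$
for every $s\in H$ of length one. Since $K_{w_g}(so)=G(o,w_{s^{-1}g})/G(o,w_g)$, induction on $|g|$ gives
$$G(o,w_g)\geq\chi(g)^{-1}e^{-\beta|g|/4}G(o,z^no).$$
Moreover, $G(w_g,z^{2n}o)=G(o,w_{g^{-1}})$. The characters cancel in the product, and we find
$$\sum_{|g|\leq\epsilon n}G(o,w_g)G(w_g,z^{2n}o)\geq e^{\beta\epsilon n/2-\beta}\,G(o,z^no)^2.$$

On the other hand, consider the chain started at $o$ and conditioned by $g_{z^{2n}o}$. By Lemma~\ref{lemhitting}, the left side is at most $CG(o,z^{2n}o)$ times the expected number of balls $B(w_g,3)$ that it visits. These balls have bounded overlap and lie in $B(o,Cn)$. By Lemma~\ref{lemoccupation}(2), the left side is at most $CnG(o,z^{2n}o)$. This contradicts \eqref{eqsubexp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corclass}]
Theorem~\ref{thmflats} shows that (4) implies (1) and (2). Theorem~\ref{thmcentralizer} shows that each of (1) and (2) implies (3).

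By \cite{HK}, $X$ has isolated flats as soon as $\Gamma$, or a subgroup of finite index, is hyperbolic relative to virtually abelian subgroups. For virtually cocompact special groups, Genevois \cite{Gen} proved that (3) implies this.

In dimension three, we may assume that $M$ is orientable and apply geometrization. As $M$ is aspherical and $\Gamma$ is nonamenable, each geometric piece is hyperbolic or is Seifert fibered over a hyperbolic orbifold. The group of a piece of the second kind contains $\F_2\times\Z$, so (3) implies that all pieces are hyperbolic. In that case $\Gamma$ is hyperbolic relative to virtually abelian subgroups by Dahmani's combination theorem \cite{Da}, which gives (4).
\end{proof}

\section{Refraction: proof of Theorem~\ref{thmrefraction}}\label{secrefr}

\subsection{Slabs}
Put $\kappa=10^{-5}$. In the appendix we construct a closed rank one manifold of dimension three, and a number $\alpha>0$, with the following properties.

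The space $X$ contains a convex subset $Z=Y\times\R$, where $Y$ is the universal cover of a compact surface $\Sigma$ with geodesic boundary. Let $t$ be the coordinate along $\R$. A subgroup $\pi_1(\Sigma)\times\langle z\rangle$ of $\Gamma$ acts on $Z$ factor by factor, and $z$ adds a constant $\ell>0$ to $t$.

The space $X$ also contains a family of disjoint \emph{slabs}. Each slab $S$ separates $X$ and is isometric to $\R^2\times[0,\pi/\rho_S]$. Either $\rho_S=25\alpha$ and $S$ is \emph{narrow}, or $\rho_S=5\alpha$ and $S$ is \emph{wide}. A slab that meets $Z$ is the product with $\R$ of a flat strip in the interior of $Y$, and some element of $\pi_1(\Sigma)$ translates along this strip. We let $s_S:Z\to\R$ be the arclength coordinate of the projection to the middle line of the strip.

\begin{itemize}
\item[(P1)] We have $|\nabla s_S|\leq1$ on $Z$, and $|\nabla s_S|\leq\kappa$ on $\partial Z$ and on the other slabs of $Z$. The function $s_S$ is bounded on each of these other slabs.
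\item[(P2)] On each side of a slab of $Z$ there are narrow and wide slabs of $Z$. Slabs are at distance more than $2$ from each other and from $\partial Z$.
\item[(P3)] Let $\Omega\subset X$ be open, with Dirichlet Green's function $G^\Omega$. Let $\psi$ be locally Lipschitz on $\Omega$, with $|\nabla\psi|\leq56\alpha$ everywhere and $|\nabla\psi|^2\leq0.999\rho_S^2$ on each slab $S$. If $B(x,1)$ and $B(y,1)$ have disjoint interiors contained in $\Omega$, then
$$G^\Omega(x,y)\leq Ce^{\psi(x)-\psi(y)},$$
where $C$ depends only on $M$.
\end{itemize}

Take $o\in Z$ with $t(o)=0$, at distance more than $1$ from the slabs. Put $u=3\alpha$, and let $\mathcal E$ be the set of $h\in\mathcal H$ such that $h(zx)=e^{u\ell}h(x)$ for all $x$.

Let $S$ be a slab of $Z$, and let $\gamma\in\pi_1(\Sigma)$ translate along it in the direction of increasing $s_S$. Let $S'$ be a slab of $Z$ separated from $o$ by $S$. For $m\geq1$, let $n$ be the translation length of $\gamma^m$. Let $\Pi_m$ be the surface at distance $1$ from $\gamma^mS'$ on the side of $o$. It separates $X$. The coordinates $s=s_{S'}\circ\gamma^{-m}$ and $t$ identify it with $\R^2$, by a map which is bi-Lipschitz uniformly in $m$.

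Let $\nu_m$ be the distribution of the first hit of $\Pi_m$ by Brownian motion started at $o$. For $h\in\mathcal E$, put $\nu^h_m=h\nu_m/h(o)$. In the next two lemmas, constants depend on $S$ and $S'$, but not on $m$ or $h$.

\begin{lemma}\label{lemtwobounds}
Let $w\in\Pi_m$ have coordinates $(s,t)$, and put $\sigma=\sqrt{\rho_S^2-u^2}$.
\begin{enumerate}
\item For $h\in\mathcal E$, we have $h(w)/h(o)\leq C(n+|s|)\exp(ut+\sigma n+25\alpha|s|)$.
\item If $|u'|\leq4\alpha$, $\sigma'\geq0$ and $u'^2+\sigma'^2\leq0.998\rho_S^2$, then
$$\nu_m(B(w,1/2))\leq C\exp(-u't-\sigma'n-27\alpha|s|).$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $x,y$ lie in the middle plane of a slab of width $\pi/\rho$, at distance $r\geq1$. Separating variables writes the Dirichlet Green's function of the slab at $(x,y)$ as a sum of nonnegative terms. The first is a constant times the decaying modified Bessel function of order zero at $\rho r$. Hence $G(x,y)\geq cr^{-1/2}e^{-\rho r}$. Lemma~\ref{lemhitting} gives $g_y(x)h(y)\leq Ch(x)$, so
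$$h(y)\leq C(1+r)^{1/2}e^{\rho r}h(x).$$
This bound also holds for $r\leq1$.

Put $t^*=nu/\sigma$. Go from $o$ to the middle plane of $S$, and move in it by $n$ horizontally and $t^*$ vertically. Cross to the middle plane of $\gamma^mS'$, and move horizontally to the coordinate $s$. Finally, go to $\Pi_m$ and apply the power of $z$ that brings the height closest to $t$. The passages between these moves have bounded length. Therefore
$$h(w)/h(o)\leq C(n+|s|)\exp\big(\rho_S\sqrt{n^2+t^{*2}}+25\alpha|s|+u(t-t^*)\big).$$
It remains to note that $\rho_S\sqrt{n^2+t^{*2}}-ut^*=\sigma n$.

(2) Let $\Omega$ be the component of $X\setminus\gamma^mS'$ containing $o$. Define $\psi=u't+\sigma's_S+27\alpha|s|$ on $Z\cap\Omega$, and extend it to $\Omega$ through the closest point projection to $Z$, which is $1$-Lipschitz. Then $|\nabla\psi|\leq56\alpha$. By (P1), on $S$ we have
$$|\nabla\psi|^2\leq u'^2+(\sigma'+27\alpha\kappa)^2\leq0.999\rho_S^2.$$
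On the other slabs of $Z\cap\Omega$, and outside $Z$, we have
$$|\nabla\psi|^2\leq16\alpha^2+(52\alpha\kappa)^2\leq0.999(5\alpha)^2.$$
So (P3) applies.

The points $\gamma^{-m}o$ stay within a bounded distance of $S$, and $\gamma^{-m}w$ is at distance $1$ from $S'$. By (P1), $\psi(o)\leq C$ and $s_S(w)\geq n-C$. Hence $G^\Omega(o,w)\leq C\exp(-u't-\sigma'n-27\alpha|s|)$. Finally, $G^\Omega(\cdot,w)$ is superharmonic in $\Omega$ and bounded below on $B(w,1/2)$. The probability of hitting this ball before leaving $\Omega$ is thus at most $CG^\Omega(o,w)$.
\end{proof}

For $w=(y,t)\in Z$, call $t/d_Y(o,y)$ the \emph{slope} of $w$. It is the cotangent of the angle at $o$ between $[o,w]$ and the vertical direction.

\begin{lemma}\label{lemslope}
For each $m$, the function $\sup_{h\in\mathcal E}h/h(o)$ is $\nu_m$-integrable. Let $P_m\subset\Pi_m$ be the set of points of slope greater than $0.21$ if $S$ is narrow, and the set of points of slope less than $0.29$ if $S$ is wide. Then $\sup_{h\in\mathcal E}\nu_m^h(P_m)\to0$ as $m\to\infty$.
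\end{lemma}

\begin{proof}
By Lemma~\ref{lemtwobounds}, the $\nu_m$-integral of $\sup_{h\in\mathcal E}h/h(o)$ over a unit square around $(s,t)$ is at most
$$C(n+|s|)\exp\big((u-u')t+(\sigma-\sigma')n-2\alpha|s|\big).$$
The choices $(u',\sigma')=(4\alpha,0)$ for $t\geq0$ and $(0,0)$ for $t\leq0$ prove integrability. Note also that $n-C\leq d_Y(o,y)\leq n+|s|+C$ on $\Pi_m$.

If $S$ is narrow, then $\sigma=\sqrt{616}\,\alpha<24.82\alpha$. Take $(u',\sigma')=(4\alpha,24.65\alpha)$. The exponent is at most $\alpha(-t+0.17n-2|s|)$. For large $m$, we have $t\geq0.2n$ on $P_m$. Summing over squares gives $\nu^h_m(P_m)\leq Cne^{-0.03\alpha n}$.

If $S$ is wide, then $\sigma=4\alpha$. Take $(u',\sigma')=(0,4.99\alpha)$. The exponent is $\alpha(3t-0.99n-2|s|)$. For large $m$, we have $t\leq0.3(n+|s|)$ on $P_m$. Summing over squares gives $\nu^h_m(P_m)\leq Cne^{-0.09\alpha n}$.
\end{proof}

\subsection{A conditioned path with no limit}
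\begin{proof}[Proof of Theorem~\ref{thmrefraction}]
We construct slabs $S_1,S_2,\dots$ of $Z$, alternately narrow and wide. Start with any narrow slab $S_1$. Given $S=S_i$, use (P2) to choose $S'$ of the other type, separated from $o$ by $S$. Choose $m$ so large that $\nu^h_m(P_m)\leq2^{-i}$ for all $h\in\mathcal E$, and put $S_{i+1}=\gamma^mS'$. Write $\Pi^i$, $P^i$ and $\nu^i$ for $\Pi_m$, $P_m$ and $\nu_m$. Each slab separates the next one from $o$, so the slabs and the surfaces $\Pi^i$ leave every compact set.

Choose $y_j\in S_j$ and put
$$h_j=\sum_{k\in\Z}e^{uk\ell}g_{z^ky_j}.$$
Apply (P3) with $\Omega=X$ and with $\psi$ equal to $\pm4\alpha t$ composed with the projection to $Z$. This shows that the series converges, so $h_j\in\mathcal E$. For $j>i$, all the poles of $h_j$ lie beyond $\Pi^i$. The strong Markov property then gives $\int h_j\,d\nu^i=h_j(o)$.

A subsequence of $h_j/h_j(o)$ converges to a positive harmonic function $h\in\mathcal E$. By Lemma~\ref{lemslope} and dominated convergence, $\int h\,d\nu^i=h(o)$ for every $i$. In other words, Brownian motion started at $o$ and conditioned by $h$ hits every $\Pi^i$ almost surely, and its first hit $w_i$ has law $h\nu^i/h(o)$.

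By the Borel--Cantelli lemma, almost surely $w_i\notin P^i$ for all large $i$. The slope of $w_i$ is then at most $0.21$ for odd $i$ and at least $0.29$ for even $i$. So the path has no limit in $\overline X$.

The same path converges in the Martin compactification, which therefore does not dominate the visual one. Since $\Gamma$ contains $\pi_1(\Sigma)\times\langle z\rangle$, Theorem~\ref{thmcentralizer} shows that the visual compactification does not dominate the Martin one.
\end{proof}

We end with two questions that these arguments leave open.

\medskip
1. \textit{If the two compactifications coincide for a closed rank one manifold of arbitrary dimension, must its flats be isolated?}

\medskip
2. \textit{What is the homeomorphism type of the Martin boundary for a nonpositively curved graph manifold?}

\appendix
\section{Construction of the graph manifold}

\subsection{The metric}
Take a hyperbolic surface of genus two with one geodesic boundary component $\mathsf c$. Let $\mathsf a$ and $\mathsf b$ be disjoint simple closed geodesics with connected complement. By making these three curves short, we can give them disjoint collars of any prescribed width $R$, with metric $dr^2+\cosh^2(r)\,ds^2$. Fix $R$ with $\cosh1/\cosh R\leq\kappa$.

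In each collar, replace $\cosh r$ by a smooth positive even convex function which is constant near $0$ and equals $\cosh r$ for $|r|\geq1$. The resulting surface $\Sigma_0$ has nonpositive curvature and is flat near the three curves. Let $\Sigma$ be obtained from $\Sigma_0$ by inserting flat cylinders of lengths $l$ and $5l$ along $\mathsf a$ and $\mathsf b$. Put $\alpha=\pi/(25l)$. The number $l$ will be chosen large.

Let $S^1$ be a circle with the same length $\ell$ as $\mathsf c$. Glue $\Sigma\times S^1$ to $\Sigma_0\times S^1$ along their boundary tori, by an isometry exchanging the two circle factors. The result $M$ is a smooth closed manifold of nonpositive curvature. It is one of Gromov's graph manifolds \cite{Gr}, and these have rank one. We let $Z$ be a component of the preimage of $\Sigma\times S^1$ in $X$. The slabs are the components of the preimages of the two inserted cylinders times $S^1$.

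Property (P2) holds by the choice of the curves and of $R$. For (P1), follow a geodesic of $Y$ leaving the middle line of a strip orthogonally, and consider the Jacobi field obtained by sliding its starting point. Its norm equals $1/|\nabla s_S|$. This norm is convex, starts at $1$ with zero derivative, and is at least $\cosh R/\cosh1$ when the geodesic leaves the collar. This gives the two gradient bounds. Distinct strips have bounded projections to each other, because they follow axes with no common endpoint in the Gromov hyperbolic space $Y$.

\subsection{Agmon's estimate}
It remains to prove (P3). Let $M_0$ be the complement in $M$ of the interiors of the inserted pieces. It is compact and connected, it does not depend on $l$, and its fundamental group is nonamenable. Each component $N$ of its preimage in $X$ is a copy of its universal cover. There is $c_1>0$, independent of $l$, such that every smooth compactly supported $f$ satisfies
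$$\int_N|\nabla f|^2\geq c_1\int_Nf^2+c_1\int_{\partial N}f^2.$$
Indeed, apply the $\ell^2$ spectral gap of the Cayley graph of $\pi_1(M_0)$ to the averages of $f$ over fundamental domains, and then use the Poincar\'e and trace inequalities on these domains.

On an interval $[0,b]$, we have
$$\int_0^bf'^2+c_1\big(f(0)^2+f(b)^2\big)\geq k^2\int_0^bf^2,$$
where $k\in(0,\pi/b)$ solves $k\tan(kb/2)=c_1$. Note that $kb\to\pi$ as $b\to\infty$. Apply this across each slab and add up the inequalities. For large $l$, we obtain $\int_X|\nabla f|^2\geq\int_XVf^2$, where $V=0.9995\rho_S^2$ on each slab $S$ and $V=c_1$ elsewhere. Fix such an $l$ for which also $(56\alpha)^2\leq c_1/2$. Then every $\psi$ as in (P3) satisfies $V-|\nabla\psi|^2\geq\epsilon$, for a constant $\epsilon>0$.

We conclude by Agmon's method \cite{Ag}. Truncating $\psi$ outside its range on $B(x,1)\cup B(y,1)$, we may assume that it is bounded. Let $\chi$ be the indicator function of $B(x,1/2)$, and let $f=G^\Omega\chi\in H^1_0(\Omega)$. Testing the equation $-\Delta f=\chi$ against $e^{2\psi}f$ gives
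$$\epsilon\int e^{2\psi}f^2\leq\int|\nabla(e^\psi f)|^2-\int|\nabla\psi|^2e^{2\psi}f^2=\int e^{2\psi}f\chi.$$
By the Cauchy--Schwarz inequality, $\|e^\psi f\|_2\leq Ce^{\psi(x)}$. Harnack's inequality near $x$ and near $y$ then gives
$$G^\Omega(x,y)\leq C\|f\|_{L^2(B(y,1/2))}\leq Ce^{\psi(x)-\psi(y)}.\qed$$

\begin{thebibliography}{99}
\bibitem{AB} S. Adams and W. Ballmann, \emph{Amenable isometry groups of Hadamard spaces}, Math. Ann. 312 (1998).
\bibitem{Ag} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.
\bibitem{An87} A. Ancona, \emph{Negatively curved manifolds, elliptic operators, and the Martin boundary}, Ann. of Math. 125 (1987).
\bibitem{An90} A. Ancona, \emph{Th\'eorie du potentiel sur les graphes et les vari\'et\'es}, Lecture Notes in Math. 1427, Springer, 1990.
\bibitem{AS} M. Anderson and R. Schoen, \emph{Positive harmonic functions on complete manifolds of negative curvature}, Ann. of Math. 121 (1985).
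\bibitem{Ba89} W. Ballmann, \emph{On the Dirichlet problem at infinity for manifolds of nonpositive curvature}, Forum Math. 1 (1989).
\bibitem{Ba95} W. Ballmann, \emph{Lectures on spaces of nonpositive curvature}, Birkh\"auser, 1995.
\bibitem{BL} W. Ballmann and F. Ledrappier, \emph{The Poisson boundary for rank one manifolds and their cocompact lattices}, Forum Math. 6 (1994).
\bibitem{BR} P. Bowers and K. Ruane, \emph{Boundaries of nonpositively curved groups of the form $G\times\Z^n$}, Glasgow Math. J. 38 (1996).
\bibitem{Br} R. Brooks, \emph{The fundamental group and the spectrum of the Laplacian}, Comment. Math. Helv. 56 (1981).
\bibitem{CFL} J. Cao, H. Fan and F. Ledrappier, \emph{Martin points on open manifolds of non-positive curvature}, Trans. Amer. Math. Soc. 359 (2007).
\bibitem{CY} S. Y. Cheng and S. T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. 28 (1975).
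\bibitem{CK} C. Croke and B. Kleiner, \emph{Spaces with nonpositive curvature and their ideal boundaries}, Topology 39 (2000).
\bibitem{Da} F. Dahmani, \emph{Combination of convergence groups}, Geom. Topol. 7 (2003).
\bibitem{DG} M. Dussaule and I. Gekhtman, \emph{Stability phenomena for Martin boundaries of relatively hyperbolic groups}, arXiv:1909.01577.
\bibitem{DGGP} M. Dussaule, I. Gekhtman, V. Gerasimov and L. Potyagailo, \emph{The Martin boundary of relatively hyperbolic groups with virtually abelian parabolic subgroups}, arXiv:1711.11307.
\bibitem{GGPY} I. Gekhtman, V. Gerasimov, L. Potyagailo and W. Yang, \emph{Martin boundary covers Floyd boundary}, Invent. Math. 223 (2021).
\bibitem{Gen} A. Genevois, \emph{Algebraic characterisation of relatively hyperbolic special groups}, Israel J. Math. 241 (2021).
\bibitem{Ger} V. Gerasimov, \emph{Floyd maps for relatively hyperbolic groups}, Geom. Funct. Anal. 22 (2012).
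\bibitem{Go} S. Gou\"ezel, \emph{Martin boundary of random walks with unbounded jumps in hyperbolic groups}, Ann. Probab. 43 (2015).
\bibitem{Gr} M. Gromov, \emph{Manifolds of negative curvature}, J. Differential Geom. 13 (1978).
\bibitem{GJT} Y. Guivarc'h, L. Ji and J. C. Taylor, \emph{Compactifications of symmetric spaces}, Birkh\"auser, 1998.
\bibitem{HK} G. C. Hruska and B. Kleiner, \emph{Hadamard spaces with isolated flats}, Geom. Topol. 9 (2005); erratum, 13 (2009).
\bibitem{Ka} A. Karlsson, \emph{Free subgroups of groups with nontrivial Floyd boundary}, Comm. Algebra 31 (2003).
\bibitem{LS} T. Lyons and D. Sullivan, \emph{Function theory, random paths and covering spaces}, J. Differential Geom. 19 (1984).
\bibitem{NS} P. Ney and F. Spitzer, \emph{The Martin boundary for random walk}, Trans. Amer. Math. Soc. 121 (1966).
\bibitem{Nu} E. Nummelin, \emph{A splitting technique for Harris recurrent Markov chains}, Z. Wahrsch. Verw. Gebiete 43 (1978).
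\bibitem{PW} M. Picardello and W. Woess, \emph{The full Martin boundary of the bi-tree}, Ann. Probab. 22 (1994).
\bibitem{Su} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987).
\bibitem{Tr} H. C. Tran, \emph{Relations between various boundaries of relatively hyperbolic groups}, Internat. J. Algebra Comput. 23 (2013).
\bibitem{Yau} S. T. Yau, \emph{Open problems in geometry}, Proc. Sympos. Pure Math. 54, Part 1, Amer. Math. Soc., 1993.
\end{thebibliography}
\end{document}
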